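\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\pf}[1][]{\medskip\noindent{\bf Proof#1: }}
\newcommand{\qed}{\hfill$\square$\medskip}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{{\cal A}}
\newcommand{\B}{{\cal B}}
\begin{document}

\title{Typical Orbits of Polynomials and a\\
Fatou-Shishikura Inequality for Attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A polynomial $f:\mathbb C\to\mathbb C$ of degree $d>1$ has at most $d-1$
critical points, and each attracting or parabolic cycle draws in one of
them. The Julia set $J$ can have positive area, and then it carries
attractors of its own. Write $\omega(z)$ for the limit set of the orbit of
$z$. We call a closed set $A\subseteq J$ an {\em attractor} if
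$\omega(z)\subseteq A$ for a set of $z\in J$ of positive area; the notion is
adapted from Milnor \cite{Mi1}. A compact set $X$ is {\em invariant} if
$f(X)\subseteq X$, and {\em hyperbolic} if in addition $|(f^n)'|>1$ on $X$
for some $n$.

We show that attractors in $J$ are also governed by the critical points.
No assumption is made about indifferent cycles, renormalization, a priori
bounds or the connectivity of $J$.

\begin{theorem}\label{typ}
Let $f$ be a polynomial of degree $d>1$. For Lebesgue almost every $z\in J$,
the set $\omega(z)$ contains a critical point. Equivalently, every compact
invariant subset of $J$ without critical points has zero area.
\end{theorem}

The critical points drawn in by attracting and parabolic cycles lie outside
$J$, so the counts add:

\begin{corollary}
If $f$ has $k$ pairwise disjoint attractors in $J$, and $l$ cycles in
$\mathbb C$ which are superattracting, attracting or parabolic, then
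$k+l\le d-1$.
\end{corollary}

Lyubich \cite{L1} proved that $\omega(z)$ lies in the closure of the
postcritical set for almost every $z\in J$. With one critical point, the
typical limit set is therefore determined:

\begin{corollary}
Let $f(z)=z^d+c$, where $c\in\mathbb C$ is arbitrary. For almost every
$z\in J$, the set $\omega(z)$ is the closure of the critical orbit.
\end{corollary}

Theorem \ref{typ} rests on a second result, which extends the finiteness of
indifferent cycles to arbitrary invariant sets.

\begin{theorem}\label{fin}
There is a number $N(d)$ such that the Julia set of a polynomial of degree
$d$ contains at most $N(d)$ pairwise disjoint nonhyperbolic compact invariant
sets. In particular, all but at most $N(d)$ of its minimal sets are
hyperbolic.
\end{theorem}

The sharp bound on nonrepelling cycles is due to Douady and Hubbard \cite{D}
for polynomials and to Shishikura \cite{Sh} for rational maps. Epstein
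\cite{E} refined it using quadratic differentials. Kiwi \cite{K} and Blokh,
Childers, Levin, Oversteegen and Schleicher \cite{B+} refined it using
external rays. Ma\~n\'e \cite{Ma} showed that a nonhyperbolic compact
invariant subset of $J$ without critical or parabolic points meets the limit
set of a recurrent critical point. This bounds neither the number nor the
area of such sets.

For interval maps the analogue of Theorem \ref{typ} has long been known
(see \cite{L2}); the measurable problems for complex maps are surveyed in
\cite{L3}. They acquired content for polynomials when Buff and Ch\'eritat
\cite{BC} found Julia sets of positive area, followed by Avila and Lyubich
\cite{AL}. The closest earlier results use renormalization. Cheraghi \cite{C}
described typical orbits of quadratic polynomials with an indifferent fixed
point of high type. Lim \cite{Li1}, using the bounds of Dudko and Lyubich
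\cite{DL}, proved that the postcritical set has zero area for every rotation
number; see also \cite{Li2} on area, and \cite{DLZ} for multicritical bounds.
Theorem \ref{typ} has no purely local proof, since Biswas \cite{Bi}
constructed germs with hedgehogs of positive area.

Our argument uses no renormalization. In the hyperbolic metric of the region
inside an equipotential, $f$ expands up to an integrable error. An orbit which
avoids the critical points must therefore expand, or else meet disks on which
some iterate is close to the identity. Such an iterate approximates a flow
whose trajectories nearly close up, turning clockwise or counterclockwise.
Near a density point both senses occur, and they separate orbit closures.
Positive area would thus produce infinitely many disjoint nonhyperbolic sets,
against Theorem \ref{fin}.

Several ideas are borrowed. That the failure of expansion has finite
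hyperbolic area is the principle of Ye \cite{Y}. Nearly invariant curves go
back to P\'erez-Marco's theory of hedgehogs \cite{PM}, and nearly invariant
disks are central in \cite{DL}. The vector field picture, in which a definite
share of area turns the other way, comes from \cite{BC}. Lemma \ref{val}
combines the Wiman-Valiron method \cite{H} with Fatou's argument for petals.
We do not treat rational maps, find the best $N(d)$, or bound the number of
ergodic components. For background see \cite{Mi2}.

\section{Returns, Thinness and Finiteness}

Let $K$ be the filled Julia set and $G$ its Green function, so that
$G\circ f=d\,G$. We write $D(p,r)$ for a Euclidean disk, $p_j=f^j(p)$, and
$V_n(z)=f^n(z)-z$. For small $\eta>0$, an integer $n\ge1$ is an
{\em $\eta$-return at $(p,r)$} if
\[
|V_n(p)|\le\eta r,\qquad |V_n'(p)|\le\eta,\qquad
f^n\text{ is univalent on }D(p,r/\eta).
\]
We call $r$ the {\em scale}, and put $r_j=r|(f^j)'(p)|$. Two remarks are used
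throughout.

\smallskip\noindent
{\em Transport.} By Koebe's theorems, $f^{2n}$ is univalent on
$D(p,r/5\eta)$, and $n$ is a $20\eta$-return at $(p_j,r_j)$ for $j\le n$.

\smallskip\noindent
{\em Shrinking.} For each $r>0$, only finitely many iterates are univalent on
some disk of radius $r$ centered on $J$. Hence for returns at points of $J$,
the quantity $\max_{j\le n}r_j$ tends uniformly to $0$ when $n\to\infty$, and
also when $r\to0$.

\smallskip
A set $E\subseteq J$ is {\em thin} if for every $\eta$ there is $r(\eta)>0$
such that an $\eta$-return exists at $(x,r)$ whenever $x\in E$ and
$r\le r(\eta)$. A point $x$ is thin if $\{x\}$ is. A {\em free set} is a
compact invariant $X\subseteq J$ without critical points, and $\Lambda(X)$
denotes the set of its thin points.

\begin{proposition}\label{thin}
Let $X$ be a free set.
\begin{itemize}
\item[(a)] $\Lambda(X)$ is compact, invariant and thin, and $f$ is injective
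on it.
\item[(b)] If $X$ is not hyperbolic then $\Lambda(X)\ne\varnothing$.
\item[(c)] If $z\in X$ is a density point of $J$ then
$\omega(z)\subseteq\Lambda(X)$.
\end{itemize}
\end{proposition}

\begin{proposition}\label{split}
Let $X$ be a free set and let $E\subseteq\Lambda(X)$ have positive area.
There are sets $E^+,E^-\subseteq E$ of positive area such that the orbit
closures of $x$ and $y$ are disjoint whenever $x\in E^+$ and $y\in E^-$.
\end{proposition}

\begin{proposition}\label{count}
The number of pairwise disjoint free sets, each containing a nonparabolic
thin point, is bounded in terms of $d$.
\end{proposition}

Section \ref{local} studies iterates close to the identity, and Section
\ref{global} proves the three propositions.

\pf[ of Theorem \ref{fin}]
In a disjoint family, at most $d-1$ sets contain a critical point and at most
$d-1$ contain a parabolic cycle. Propositions \ref{thin}(b) and \ref{count}
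bound the number of the others.\qed

\pf[ of Theorem \ref{typ}]
If $\omega(z)$ contains no critical point, then $z$ lands in one of the
countably many free sets consisting of the points of $J$ whose orbits stay at
distance at least $1/k$ from the critical points. So it suffices to show that
a free set $X$ has zero area. Put $\Lambda=\Lambda(X)$.

Suppose $\Lambda$ has positive area. Set $E_0=\Lambda$ and
$E_{i+1}=E_i^+$, and choose nonperiodic points $x^{(i)}\in E_i^-$. Their orbit
closures are pairwise disjoint, contrary to Proposition \ref{count}. Thus
$\Lambda$ is null.

By Proposition \ref{thin}, almost every orbit in $X$ converges to $\Lambda$,
and $f$ is injective on a neighborhood $U$ of $\Lambda$. An orbit which
converges to $\Lambda$ without landing in it meets one of the sets
\[
W_k=\{z\in X\cap U:\ z_n\in U\text{ and }
{\rm dist}(z_n,\Lambda)<1/k\le{\rm dist}(z,\Lambda)\text{ for all }n\ge1\}.
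\]
By injectivity, $W_k$ meets each grand orbit at most once. Such a subset of
$J$ is null by Sullivan's argument: otherwise the invariant Beltrami
differentials supported on $J$ would form a space of infinite dimension,
whereas this space is finite-dimensional \cite{Su,MS}. Hence $X$ is null.\qed

\section{Local Considerations}\label{local}

In what follows $\eps>0$ is smaller than a suitable absolute constant, and
the constants in $O(\cdot)$ are absolute. Fix integers $1\le q<q'$ and write
\[
g=f^q,\qquad h=f^{q'},\qquad V=V_q,\qquad H=V_{q'}.
\]
We regard $V$ as a vector field, with flow $\phi_\tau$ in complex time.

A {\em $V$-curve} is a closed piecewise analytic curve which avoids the zeros
of $V$ and whose tangent makes an angle less than $\pi/8$ with $V$. A
{\em loop} is a simple $V$-curve. A $V$-curve is a closed walk in a finite
directed planar graph, so as a cycle it is a sum of loops. The {\em sign}
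$\sigma$ of a loop is $+1$ if it runs counterclockwise, and $-1$ otherwise.

By the theorem of turning tangents, a loop encloses exactly one zero $\alpha$
of $V$, which is simple; this is its {\em center}. Since
$2\pi i\sigma/V'(\alpha)=\oint dz/V$ has positive real part, $\sigma$ is the
sign of $\Im V'(\alpha)$. For $\tau$ in the sector
\[
\Sigma_\sigma=\{\tau\neq 0:|\arg(\tau/\sigma i)|<\pi/4\}
\]
the field $\tau V$ points inward along the loop, so $\phi_\tau$ maps the
closed inside into the inside. By the Schwarz Lemma, the {\em inward flow}
$\phi_{\sigma is}$ converges there uniformly to $\alpha$ as $s\to+\infty$.

Define
\begin{align*}
\ell_0(z)&=\max\{|(H/V)(z)|,\ |V'(z)|,\ |H'(z)|\},\\
\ell(z)&=\max_{|\zeta|\le1/\eps}
\max\{|(H/V)(z)|,\ |V'(z+\zeta V(z))|,\ |H'(z+\zeta V(z))|\},
\end{align*}
where $H/V$ is evaluated as a rational function. Call $p$ {\em admissible} if
$\ell(p)\le2\eps$, and let $\A$ be the bounded open set $\{\ell<2\eps\}$.

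Let $p$ be admissible with $a=|V(p)|>0$. Then $q'$ is a $2\eps$-return at
$(p,a)$, and $f^j$ is univalent on $D(p,a/2\eps)$ for $j\le10q'$. As iterates
commute, Koebe's theorem gives, for $z\in D(p,1000a)$ and $j\le9q'$,
\begin{equation}\label{chart}
\begin{aligned}
(f^j)'(z)&=(f^j)'(p)(1+O(\eps)), & H(z)&=O(\eps a),\\
V(f^j(z))&=(f^j)'(p)V(p)(1+O(\eps)),\quad & H'(f^j(z))&=O(\eps).
\end{aligned}
\end{equation}
Thus $V$ is nearly the same constant field in all the charts $f^j$.

\begin{lemma}\label{loop}
There is a loop $\gamma=\gamma(p)$ through $p$, with sign $\sigma$ and center
$\alpha$ say, such that $\gamma^+=\phi_{-100\sigma i}(\gamma)$ is also a loop.
Let $\Delta=\Delta(p)$ be the inside of $\gamma^+$ and
$p^+=p-100\sigma iV(p)$. Then:
\begin{itemize}
\item[(a)] $\gamma\subset\bigcup_{j<q'}f^j(D(p,2a))$,
\ $\gamma^+\subset\bigcup_{j<q'}f^j(D(p^+,2a))$, \ and $D(p,60a)\subset\Delta$.
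\item[(b)] For $j\le3q'$, the map $f^j$ has no critical point in
$\overline\Delta$ and takes $\Delta$ univalently onto the inside of a loop
with sign $\sigma$ and center $f^j(\alpha)$.
\item[(c)] Every loop in $\bigcup_{j\le3q'}f^j(\Delta)$ has sign $\sigma$.
\item[(d)] If $|V_n|\le|V|$ on $\gamma^+$ then $f^n(\alpha)=\alpha$. In
particular $h(\alpha)=\alpha$.
\end{itemize}
\end{lemma}

\pf
Let $p^-=p+O(\eps a)$ satisfy $h(p^-)=p$. For $0\le j<q'$, join $p_j$ to
$p_{(j+q)\bmod q'}$ by the arc $f^j([p,g(p)])$ if $j+q<q'$, and by
$f^j([p,g(p^-)])$ otherwise. Following these arcs from $p$ gives a closed
curve, which is a $V$-curve by (\ref{chart}). Let $\gamma$ be one of its
loops through $p$. The flow is injective and preserves $V$, so it carries
loops to loops. Computing it in the charts gives (a); the last inclusion holds
because $\Delta$ contains the sector swept out from $\phi_{-100\sigma i}(p)$.

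(b) We have $(h^3)'=1+O(\eps)$ on $\gamma^+$, hence on $\overline\Delta$, so
there are no critical points. On $\gamma^+$ we have
$V\circ f^j=(f^j)'V(1+O(\eps))$, so $\alpha$ is the only zero of $V\circ f^j$
in $\Delta$. The $V$-curve $f^j\circ\gamma^+$ therefore has winding number
$\sigma$ about $f^j(\alpha)$ and $0$ about all other zeros of $V$. Loops with
the same center have the same sign, so no cancellation occurs, and this curve
is a single loop.

(c) A loop in this union is compact and connected, so by (b) its images under
$\phi_{\sigma is}$ shrink to a point. If its sign were $-\sigma$, all these
images would enclose it.

(d) Let $F_s(z)=z+sV_n(z)$ for $0\le s\le1$. By (\ref{chart}), $V\circ F_s$
does not vanish on $\gamma^+$, so it has a single zero $\alpha_s$ in $\Delta$.
The point $F_s(\alpha_s)$ is a zero of $V$ depending continuously on $s$, so
it equals $\alpha$. Since $V(f^n(\alpha))=0$ we have $\alpha_1=\alpha$.\qed

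We call $\sigma$ and $\alpha$ the sign and center of $p$. By (a) and (c), the
sign depends only on $p$ and $q$, and not on $q'$ or on the choice of loop.
For the same reason it is locally constant among admissible points, and is
shared by every admissible $p_j$ with $j\le q'$. The center is the limit of
the inward flow, so it too is locally constant.

If admissible points tend to a zero $\beta$ of $V$, their loops approach the
finite orbit of $\beta$ and hence shrink to $\beta$, which must be their
center. We give $\beta$ the sign of $\Im V'(\beta)$. Thus the closure of each
component of $\A$ has a single sign and center, and contains no other zero
of $V$.

\begin{lemma}\label{rigid}
Suppose that $a=|V(p)|>0$, that $h$ is univalent on $D(p,\eps^{-4}a)$, and
that either $p$ is admissible or $\ell_0(p)\le3\eps/2$. Then $p$ is
admissible, and $\ell=\ell_0(p)+O(\eps^2)$ on $f^j(\overline{\Delta(p)})$ for
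all $j\le q'$.
\end{lemma}

\pf
For $i\le10q'$ the derivative $(f^i)'$ is now constant on $D(p,10a/\eps)$ up
to a factor $1+O(\eps^3)$. Since $g'\circ f^i=g'\cdot((f^i)'\circ g)/(f^i)'$,
and likewise for $h$, we get $V'=V'(p)+O(\eps^3)$ and $H'=H'(p)+O(\eps^3)$ on
$f^i(D(p,2a/\eps))$. In particular $p$ is admissible. The identity
\[
H(g(p))-H(p)=V(h(p))-V(p)=O(\eps^2a)
\]
shows that $H'(p)=O(\eps^2)$, so $H/V=(H/V)(p)+O(\eps^2)$ on
$f^i(D(p,300a))$. Hence on $f^j(\gamma^+)$ each function in the definition of
$\ell$ is within $O(\eps^2)$ of the corresponding number in $\ell_0(p)$.
These functions are holomorphic on $f^j(\Delta)$ by Lemma \ref{loop}(b,d), and
the Maximum Principle applies.\qed

Given $0<\eta\le\eps^4$, we call the pair $q<q'$ {\em primitive} at $x$ if
\begin{itemize}
\item $\ell_0(x)\le5\eps/4$, and $h$ is univalent on
$D(x,\eps^{-4}|V(x)|)$;
\item no $n$ with $0<n<q'$ satisfies both $|(V_n/V)(x)|\le\eta$ and
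$|V_n'(x)|\le\eta$.
\end{itemize}
Then $x\in\A$. The component $\Omega$ of $\A$ containing $x$ contains its
center $\alpha$, and
\begin{equation}\label{center}
\ell(\alpha)\le5\eps/4+O(\eps^2).
\end{equation}
This follows from Lemma \ref{rigid} if $V(x)\ne0$, and otherwise $x=\alpha$.

The next lemma uses the finiteness of the critical set to control the growth
of $V$.

\begin{lemma}\label{val}
Suppose that $|V|\le r$ on $D=D(w,r)$, and that $f^j(D)$ meets $D$ for at most
$M$ values of $j$ with $0\le j<q$. Then for $0<s\le r/2$,
\[
\sup_{D(w,r/2)}|V|\le(r/2s)^{\nu_0}\sup_{D(w,s)}|V|,
\]
where $\nu_0$ depends only on $d$ and $M$.
\end{lemma}

\pf
Normalize $D$ to be the unit disk. The function $\log\max_{|z|=s}|V|$ is
convex in $\log s$; let $\nu(s)$ be its right derivative. We must bound
$\nu(1/2)$, so suppose that $\nu(1/2)\to\infty$ along a sequence of examples.

Fix $T>1$. Far out in the sequence there is $s\in[1/2,3/5]$ with
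$\nu(se^{2T/\nu(s)})\le(1+1/T)\nu(s)$. Otherwise, iterating
$s\mapsto se^{2T/\nu(s)}$ from $1/2$ would make $\nu$ unbounded while
increasing $\log s$ by at most $2T(T+1)/\nu(1/2)$. Put $\nu=\nu(s)$ and let
$z_*$ maximize $|V|$ on $|z|=se^{T/\nu}$. Convexity gives
\[
|V(z_*)|\le0.7^{\nu},\qquad
\left|\frac{V(z_*e^{\zeta/\nu})}{V(z_*)}\right|\le
e^{\Re\zeta+|\Re\zeta|/T}\quad\text{for }|\Re\zeta|\le T.
\]
Let $T\to\infty$ slowly. The quotient equals $1$ at $\zeta=0$, so it tends to
$e^\zeta$. In the affine coordinate $\nu(z/z_*-1)$, shifted by a bounded
imaginary constant, we therefore have
\[
g(\zeta)=\zeta-b\,(e^\zeta+o(1)),\qquad b>0,\quad b\to0,
\]
locally uniformly on $\mathbb C$. In the coordinate $u=e^{-\zeta}$ on each
strip $|\Im\zeta-2\pi l|<\pi$, the map $g$ is $u\mapsto u+b(1+o(1))$.

Let $Q_l$ be the disk $|u-2|<1$ in the $l$-th strip, for
$1\le l\le(d-1)M+1$, and let $k=\lfloor2/b\rfloor$. Eventually each $Q_l$
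contains a critical value of $g^k$. If not, a branch of $g^{-k}$ converging to
$-\log(u-2)$ on the upper half of $Q_l$ would extend univalently to $Q_l$. By
Koebe's theorem the limit would extend holomorphically to $u=2$, which is
false.

So each $Q_l$ is visited by a critical orbit of $f$ by time $qk$. Fix a
critical point $c$, with first visit to $\bigcup Q_l$ at time $n_0$. Write any
visit time up to $qk$ as $n_0+qi+j$ with $0\le j<q$. A point of $Q_l$ stays in
a fixed compact part of its strip for $k$ iterates of $g$. Hence
$g^i(c_{n_0})\in D$, so $j$ takes at most $M$ values. For the same reason,
visits with equal $j$ lie in one strip. Thus at most $(d-1)M$ of the $Q_l$
are visited, a contradiction.\qed

\begin{lemma}\label{gen}
Given $\eps$ and $L\ge1$, there is $C=C(d,\eps,L)$ such that the following
holds for $\eta$ small enough in terms of $\eps$ and $L$. Let $w\in J$ have
an $\eta$-return at scale $r$, and let $q$ be the least $n\ge1$ with
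\begin{equation}\label{least}
|V_n(w)|\le\eps r,\qquad|V_n'(w)|\le\eps .
\end{equation}
\begin{itemize}
\item[(a)] $\sup_{D(w,2Lr)}|V|\le C\sup_{D(w,r)}|V|$.
\item[(b)] If $y\in D(w,Lr)$, $V(y)\ne0$ and $n$ is an $\eta$-return at
$(y,|V(y)|)$, then $(q,q')$ is primitive at $y$ for some $q'\le n$.
\end{itemize}
\end{lemma}

\pf
Normalize $w=0$ and $Lr=1$. The given return satisfies (\ref{least}), so
every $f^j$ with $j\le q$ is univalent on $D(0,r/\eta)$. Its derivative on
$D(0,100)$ is constant up to a factor $1+O(L\eta)$. In particular
$|V'|\le5\eps/4$ there.

(a) Suppose that $j<q$ and that $f^j(D)$ meets $D=D(0,4)$. If
$|(f^j)'(0)|\le1/2$ then $f^j$ maps $D(0,20)$ compactly into itself. If
$|(f^j)'(0)|\ge3$ then $f^j(D(0,12))\supset D(0,19)$, so $f^{q-j}$ maps
$D(0,19)$ into $D(0,13)$. Both are impossible as $0\in J$. These maps $f^j$
therefore lie in a compact family of univalent maps of $D(0,100)$, each
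sending $D(0,50)$ over $D(0,2)$. If two of them, with $j<j'$, were very
close, then $j'-j$ would satisfy (\ref{least}). So their number is bounded,
and Lemma \ref{val} applies.

(b) Let $q'$ be least with $|V_{q'}(y)|\le\eta|V(y)|$ and
$|V_{q'}'(y)|\le\eta$. Then $q'\le n$, which gives the required univalence.
If $q'\le q$, the distortion bound above shows that $q'$ satisfies
(\ref{least}). Then $q'=q$, which is absurd as $\eta<1$.\qed

It follows that {\em a nonparabolic thin point $x$ has primitive pairs with
$q$ arbitrarily large}, for each $\eps$ and each sufficiently small $\eta$.
If $x$ is not periodic, take $y=w=x$ and let $r\to0$. If $x$ is periodic, it
is irrationally indifferent. Take $q$ to be a large multiple of the period at
which $|V_q'(x)|$ is smaller than at all earlier multiples, and take $q'$
least with $|(V_{q'}/V)(x)|\le\eta$ and $|V_{q'}'(x)|\le\eta$.

\begin{lemma}\label{signs}
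Fix $\eps$, and let $E$ be a thin set of positive area. There are $\eta>0$
and arbitrarily large $q$ such that, for each $\sigma=\pm1$, the points of $E$
which have a primitive pair $(q,q')$ and sign $\sigma$ form a set of positive
area.
\end{lemma}

\pf
Let $x$ be a nonperiodic density point of $E$. Starting from $a_0=1$, let
$q_k$ be the least $n$ with $|V_n(x)|\le\eps a_{k-1}$ and $|V_n'(x)|\le\eps$,
and put $a_k=|V_{q_k}(x)|$. Then $0<a_k\le\eps a_{k-1}$ and $q_k<q_{k+1}$.
By Lemma \ref{gen}(a) the functions
\[
W_k(\zeta)=V_{q_k}(x+a_{k-1}\zeta)\Big/\sup_{D(x,a_{k-1})}|V_{q_k}|
\]
form a normal family whose limits are nonzero entire functions. Suppose that
the lemma fails. We show first that every limit $W$ is affine, and then that
$x$ is not a density point of $J$.

For fixed $L$ and large $k$, Lemma \ref{gen}(b) gives a primitive pair
$(q_k,q')$ at almost every point of $E\cap D(x,La_{k-1})$. By assumption
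almost all these points have one sign. Along a subsequence with $W_k\to W$,
this sign $\sigma$ is independent of $k$ and $L$. Let $W(\zeta)\ne0$. By
density there are points $y_k=x+a_{k-1}\zeta_k$ of sign $\sigma$ with
$\zeta_k\to\zeta$.

Consider the solution of $\Psi_k'=W_k(\Psi_k)$ with $\Psi_k(0)=\zeta_k$. It
is defined on all of $\Sigma_\sigma$, where its values lie inside the rescaled
loop $\gamma(y_k)$. Near $0$ the $\Psi_k$ converge to a univalent map, and
their values at small $\tau\in-\Sigma_\sigma$ lie outside the loop. Hence on
$\Sigma_\sigma$ they omit a fixed disk, and by Montel's theorem they converge
there to a holomorphic solution for $W$. So every trajectory of $\sigma iW$
exists for all positive time. The time-$s$ maps are injective entire
functions, hence affine, and so $W$ is affine.

Along a further subsequence $f^{q_{k-1}}$ tends, in the coordinate $\zeta$,
to a map $\lambda\zeta+b$ with $|b|=1$ and $|\lambda-1|\le\eps$. Since it
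commutes with $f^{q_k}$, we get $W(\lambda\zeta+b)=\lambda W(\zeta)$, whence
$|W'|\le\eps|W(0)|$. Therefore, for all large $k$,
\begin{equation}\label{flat}
V_{q_k}=V_{q_k}(x)(1+O(\eps))\quad\text{on }D(x,30a_{k-1}).
\end{equation}

Set
\[
\mu_k=\min_{|p-x|\le20a_k}\ \max_{|z-p|\le3a_k}G(z),
\]
and let $p$ realize the minimum. For large $k$, Lemma \ref{rigid} applies to
the pair $(q_k,q_{k+1})$ at $x$, so $p$ is admissible. By Lemma \ref{loop}(a),
$G\le d^{q_{k+1}}\mu_k$ on $\gamma(p)$, and hence inside it. By (\ref{flat}),
the sector swept out from $p$ contains a disk of radius $3a_{k-1}$ centered
within $20a_{k-1}$ of $x$. Thus
\begin{equation}\label{chain}
\mu_{k-1}\le d^{q_{k+1}}\mu_k .
\end{equation}
On the other hand, for large $k$ there is an $\eta$-return $n$ at $(x,a_k)$
with $\eta$ as small as we please. Then $n\ge q_{k+1}$, and $f^{4n}$ maps
$D(x,24a_k)$ into $D(x,25a_k)$. So $\mu_k\le d^{-4q_{k+1}}$ for large $k$.

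Fix a large $k_0$ and let $S_k=q_{k_0}+\dots+q_k$. If $n$ is a sum of
distinct $q_j$ with least index $i\ge k_0$, then induction using (\ref{flat})
gives $a_i/2\le|V_n(x)|\le2a_i$. Different sets of indices therefore have
different sums, as one sees after cancelling the common terms. It follows
that $S_k\ge2^{k-k_0}$, so $S_{k+1}\le3q_{k+1}$ for infinitely many $k$. For
these $k$, (\ref{chain}) gives
\[
\mu_{k_0}\le d^{S_{k+1}}\mu_k\le d^{-q_{k+1}}.
\]
Hence $\mu_{k_0}=0$. So for every large $k_0$, the disk $D(x,23a_{k_0})$
contains a disk of radius $3a_{k_0}$ in the interior of $K$. This contradicts
the choice of $x$.\qed

\section{Global Considerations}\label{global}

For $t>0$ let $Y=Y_t=\{G<t\}$. Its components are simply connected, and
$f^{-1}(Y)\subset Y$. Let $\rho$ be the density of the hyperbolic metric of
curvature $-1$, so that $\rho(z)\,{\rm dist}(z,\partial Y)\in[1/2,2]$. We write
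$\B(z,s)$ for hyperbolic balls and $\|\cdot\|$ for hyperbolic norms of
derivatives. Let $\delta(z)\in[0,\infty]$ be the hyperbolic distance from $z$
to the critical points.

As $t$ decreases, $\rho$ and $\delta$ increase, and $\rho$ varies continuously
by the Carath\'eodory Kernel Theorem. As $t\to0$, balls of bounded radius
centered on $J$ shrink uniformly. In particular $\delta\to\infty$ uniformly on
each free set. The constants in Lemmas \ref{window}--\ref{push} depend only
on $d$ and the stated parameters.

The {\em weight} of an orbit $z_0,\dots,z_n$ in $Y$ is
$\sum_{j<n}e^{-2\delta(z_j)}$.

\begin{lemma}\label{window}
There is $\theta>0$ such that every orbit $z_0,\dots,z_n$ of weight at most
$\theta$ has the following properties.
\begin{itemize}
\item[(a)] The branch of $f^{-n}$ taking $z_n$ to $z_0$ is defined on
$\B(z_n,2)$, and its derivative there has norm at most $2$.
\item[(b)] Given $A,\lambda>0$ there is $R$ such that, if the weight is at
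least $\theta/10$, all $\delta(z_j)\ge R$, and $\|Df^n(z_0)\|\le A$, then some
$f^m$ with $0<m<n$ moves each point of $\B(z_n,1)$ a hyperbolic distance less
than $\lambda$.
\end{itemize}
\end{lemma}

\pf
We claim that if $z\in f^{-1}(Y)$ and $\delta(z)$ is large, then the inverse
branch $\psi$ with $\psi(f(z))=z$ is defined on $\B(f(z),\delta(z)-C)$, and
\begin{equation}\label{defect}
\|Df(z)\|\ge1-Ce^{-2\delta(z)} .
\end{equation}
Let $U'\ni z$ and $U\ni f(z)$ be the components of $f^{-1}(Y)$ and $Y$.
Identify $(U,f(z))$ with the unit disk centered at $0$. Continuing $\psi$
along radii defines it off at most $d-1$ radial slits. At the tip of each
slit, $\psi$ tends to a critical point.

Let $v$ be the nearest tip, at distance $R'$ from $0$. Let $v'\in[0,v]$ lie at
distance $\min(1,R')$ from $v$. The Schwarz Lemma on $\B(0,R')$ puts
$\psi(v')$ within $R'+C$ of $z$. Components of the preimage of a ball of
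radius $1$ have bounded diameter in $U'$, since the degree is at most $d$.
Hence $\delta(z)\le R'+C$.

A single slit with tip at distance $s$ leaves conformal radius $1-e^{-2s}$.
The logarithm of the conformal radius is the integral of $\log|\zeta|$ against
harmonic measure, and adding slits decreases the harmonic measure on each
one. So our domain has conformal radius at least $(1-e^{-2R'})^{d-1}$. The
Schwarz Lemma now gives (\ref{defect}).

Let $\psi_j$ be the branch of $f^{-j}$ taking $z_n$ to $z_{n-j}$. If
$\|D\psi_j\|\le2$ on $\B(z_n,2)$, its image lies in $\B(z_{n-j},4)$. For small
$\theta$ the next branch is defined on a much larger ball, so it maps this one
into $\B(z_{n-j-1},5)$. Multiplying the estimates (\ref{defect}) on these
balls proves (a) by induction.

For (b), let $M$ be the largest number of indices $j<n$ with $z_j$ in one
ball of radius $1$. The area of a ball of radius $s$ is $O(e^s)$, so
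\[
\theta/10\le CM\int_{\{\delta\ge R-1\}}e^{-2\delta}\rho^2\le C'Me^{-R}.
\]
Thus $M\to\infty$ with $R$. By (a), applied to initial segments,
$\|D\psi_j(z_n)\|\ge1/2A$. So $M$ of the maps $\psi_j$, $1\le j\le n$, lie in
a compact family of univalent maps of $\B(z_n,2)$ into one ball of radius $5$.
Two of them, with $j<j'$, are very close. Then
$f^{j'-j}=\psi_{j'}^{-1}\circ\psi_j$ is close to the identity on
$\B(z_n,1)$.\qed

Let $n$ be a return at $(p,r)$ with $p_0,\dots,p_n\in Y$, and put
$s_j=r_j\rho(p_j)$. The {\em size} of the return is $\max_{j\le n}s_j$, and
its {\em clearance} is $\min_{j\le n}\delta(p_j)$.

\begin{lemma}\label{extend}
Given $\eta$ and $L$, for each sufficiently small $\kappa$ and each
$\lambda>0$ there is $R$ with the following property. Let $n$ be an
$\eta$-return at $(p,r)$ of size at most $\kappa$ and clearance at least $R$,
with $D(p,r/\eta)\not\subset K$. Then one of the following holds:
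\begin{itemize}
\item[(i)] $|V_m|\le\lambda r$ on $D(p,r/50\eta)$ for some $m$ with $0<m<n$;
\item[(ii)] $f^n$ is univalent on $D(p,Lr)$, and the size is less than
$\kappa/2$ unless $r\rho(p)\ge\kappa/5$.
\end{itemize}
\end{lemma}

\pf
Take $\kappa$ much smaller than $\eta$. If the size is less than $\kappa/2$,
decrease $t$ until it equals $\kappa/2$. This happens before any $p_j$ leaves
$Y$, and before $D(p,r/\eta)$ meets $\partial Y$. The clearance only improves.
Let $i\le n$ maximize $s_i$. For $j\le n$, the point $p_{j+n}$ is within
hyperbolic distance $\kappa$ of $p_j$, and $s_{j+n}/s_j\in[0.9,1.1]$.

Suppose that $p_i,\dots,p_{i+n}$ has weight at least $\theta/10$, and let $k$
be the first index at which this weight is reached. Then
$s_k/s_i=\|Df^{k-i}(p_i)\|$ lies in $[1/2,2]$. By Lemma \ref{window}(b), some
$f^m$ with $0<m<n$ is arbitrarily close to the identity on $\B(p_k,1)$, if $R$
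is large. This ball contains $f^k(D(p,r/8\eta))$, and $s_k\ge\kappa/4$. Both
$f^k$ and $f^{2n}$ are univalent on $D(p,r/5\eta)$, so we may conjugate by
$f^{2n-k}$ with bounded distortion. We get $|V_m|\le\lambda r$ on
$f^{2n}(D(p,r/8\eta))\supset D(p,r/50\eta)$, which is (i).

Otherwise $p_0,\dots,p_{2n}$ has weight at most $\theta$. Lemma
\ref{window}(a) gives $s_n\ge s_i/2\ge\kappa/4$, so $s_0\ge\kappa/5$. This is
the second assertion of (ii), since $t$ was unchanged if the size was at least
$\kappa/2$. The same lemma gives a branch of $f^{-n}$ on $\B(p_n,2)$. By
Koebe's theorem its image contains $D(p,cr/\kappa)$ for an absolute $c>0$,
and this contains $D(p,Lr)$ for small $\kappa$.\qed

\begin{lemma}\label{up}
Given $\eta$, there are $\kappa\le\eta$ and $R$ with the following property.
Suppose there is an $\eta$-return at $(p,r_*)$ of size at most $\kappa$ and
clearance at least $R$, with $D(p,r_*/\eta)\not\subset K$. Then there is an
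$\eta$-return of size at most $\kappa$ at $(p,r)$ whenever
$r_*\le r<\kappa/5\rho(p)$.
\end{lemma}

\pf
Use Lemma \ref{extend} with $L=2/\eta$ and $\lambda=\eta$. Suppose that at a
scale $r<\kappa/5\rho(p)$ there is a return with the stated size and
clearance. The least $\eta$-return $n$ at $(p,r)$ inherits both bounds.
Alternative (i) would give a smaller one, so (ii) holds. Then $n$ is an
$\eta$-return of size at most $\kappa$ at every scale in $[r,2r]$, and we
repeat.\qed

\pf[ of Proposition \ref{thin}(a,b)]
Given $\eta$, fix $t$ with $\delta\ge R$ on $X$. By Shrinking and Lemma
\ref{up} there is $r(\eta)$ such that an $\eta$-return at $(x,r_*)$, with
$x\in X$, yields one at every scale in $[r_*,r(\eta)]$. At a fixed scale the
return times are bounded, so returns pass to limits. We obtain the following
criterion.

\begin{quote}
$(*)$ Suppose that for every $\eta$, the point $x$ is a limit of points of
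$X$ having $\eta$-returns at scales tending to $0$. Then $x$ is thin, with
$r(\eta)$ depending only on $X$ and $\eta$.
\end{quote}

Thus $\Lambda(X)$ is compact and thin, and it is invariant by Transport.
Suppose $f(y)=f(y')$ with $y,y'\in\Lambda(X)$. Take $\eta$-returns $n$ at
$(y,r)$ and $n'$ at $(y',r)$, with $\eta$ and $r$ small. Then
$f^{n'+1}(y')\in f(D(y,r))$, so $f^{n+n'}(y')\in D(y,2r)$. Likewise
$f^{n+n'}(y)\in D(y',2r)$. These two points are equal and $r$ is arbitrary, so
$y=y'$. This proves (a).

Fix $A$ so large that a univalent map $\B(w,2)\to Y$, with derivative of norm
at most $1/A$ at $w$, sends $\B(w,1)$ into the ball of radius $1$ about the
image of $w$. For small $t$, cut the orbit of $z\in X$ into consecutive blocks
of weight in $[\theta/2,\theta]$, possibly followed by an infinite tail of
smaller weight. Call a block {\em expanding} if the derivative along it has
norm greater than $A$. If all blocks ending before time $n$ are expanding,
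then Lemma \ref{window}(a) gives a branch
\begin{equation}\label{branch}
f^{-n}:\B(z_n,1/2)\to\B(z,1),\qquad z_n\mapsto z .
\end{equation}

If for some $t$ all blocks of all orbits in $X$ are expanding, then
(\ref{branch}), Koebe's theorem and Shrinking give $|(f^n)'|\to\infty$
uniformly on $X$, so $X$ is hyperbolic. Otherwise, for each small $t$, some
nonexpanding block ends at a point $y\in X$. By Lemma \ref{window}(b), some
$f^m$ moves the points of $\B(y,1)$ by $o(1)$ as $t\to0$. By $(*)$, every
limit of these points $y$ is thin. This proves (b).\qed

The next lemma says that a component of $\A$ cannot end while its loops
have small size and stay far from the critical points.

\begin{lemma}\label{push}
Given $\eps$ and $\eta$, there are $\kappa$ and $R$ with the following
property. Let $(q,q')$ be primitive at $x\in J$, let $\Omega\ni x$ be the
component of $\A$, and let $p\in\overline\Omega$ with $a=|V(p)|>0$. Suppose
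that for some $t$ the return $q'$ at $(p,a)$ has size at most $\kappa$ and
clearance at least $R$. Then $f^j(\overline{\Delta(p)})\subset\A$ for
$j\le q'$. In particular $\Delta(p)\subset\Omega$.
\end{lemma}

\pf
If $V(x)\ne0$ and $\Delta(p)\subseteq\Delta(x)$, apply Lemma \ref{rigid} at
$x$. In every other case $\Delta(p)$ contains $x_i$ for some $i<q'$. Indeed,
if $V(x)=0$ then $x$ is the center $\alpha$. If not, then $\Delta(p)$ contains
$\alpha\in\Delta(x)$ and so meets $\partial\Delta(x)$, at a point of some
$f^i(D(x^+,2|V(x)|))$. The sector swept out from that point contains $x_i$.

Thus $\Delta(p)$ meets $J$, so its boundary is not contained in $K$. By Lemma
\ref{loop}(a),
\begin{equation}\label{escape}
D(p,300a)\not\subset K .
\end{equation}
Apply Lemma \ref{extend} to the $2\eps$-return $q'$, with $L=\eps^{-4}$ and
$\lambda=\eta/6$.

Suppose (i) holds, for some $m<q'$. By (\ref{chart}),
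\[
|V_m(z+\zeta V(z))/V(z)|\le2\lambda\qquad
\text{for }z\in\partial\Delta(p),\ |\zeta|\le1 .
\]
By Lemma \ref{loop}(d) this quotient is holomorphic in $z\in\Delta(p)$, so the
bound holds at $z=x_i$. If $V(x)=0$, the quotient at $x$ equals
$(V_m/V)(x)+\zeta V_m'(x)$. If $V(x)\ne0$, conjugating by $f^{q'-i}$ and using
(\ref{chart}) at $x$ gives $|V_m|\le3\lambda|V(x)|$ on $D(x,|V(x)|/2)$. In
both cases $|(V_m/V)(x)|\le\eta$ and $|V_m'(x)|\le\eta$, contrary to
primitivity.

So (ii) holds, and Lemma \ref{rigid} applies at $p$. On
$f^j(\overline{\Delta(p)})$ it gives $\ell=\ell(\alpha)+O(\eps^2)$, which is
less than $2\eps$ by (\ref{center}).\qed

\begin{lemma}\label{trap}
Fix a free set $X$, and $\eps,\eta$. If $q$ is large enough and $(q,q')$ is
primitive at $x\in X$, then $X'=\bigcup_{j<q}f^j(X\cap\Omega)$ is a compact
invariant subset of $\A$, all of whose points have the sign of $x$.
\end{lemma}

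\pf
Fix $t$ with $\delta\ge R$ on $X$, and let $p\in X\cap\overline\Omega$. If
$V(p)\ne0$, then Lemma \ref{push} applies by Shrinking. Hence $p$ and $g(p)$
lie in $\Omega$, and the $p_j$ with $j<q$ lie in $\A$ and have the same sign.
If $V(p)=0$ then $p$ is the center, which lies in $\Omega$. It is fixed by $g$
and $h$, so $\ell$ and $V'$ are constant along its cycle. Thus $X\cap\Omega$
is compact and invariant under $g$, and the lemma follows.\qed

\pf[ of Proposition \ref{split}]
The set $E$ is thin by Proposition \ref{thin}(a). Let $E^\pm$ be the two sets
in Lemma \ref{signs}, for a large $q$. By Lemma \ref{trap}, the orbit closure
of a point of $E^\pm$ consists of points of sign $\pm1$. The sign depends only
on the point and on $q$, so these closures are disjoint.\qed

\pf[ of Proposition \ref{thin}(c)]
We first find a nonparabolic thin point in $\omega(z)$. If for some $t$ all
blocks of $z$ were expanding, then (\ref{branch}) would carry gaps of the
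nowhere dense set $J$ to arbitrarily small scales about $z$, with bounded
distortion. This is impossible at a density point.

So for each small $t$, let $y=z_n$ end the first nonexpanding block, and let
$f^m$ be as in the proof of (b). As $t\to0$ we have $n\to\infty$, and by
(\ref{branch}) the density of $J$ in $\B(y,1/4)$ tends to $1$. Along a
sequence, $y$ tends to a thin point $x\in\omega(z)$.

Suppose $x$ is parabolic, and let $U$ be a small neighborhood of its cycle.
Near $x$, the set $J-\{x\}$ lies in the repelling petals, and within a
horizontal strip in each repelling Fatou coordinate. The density condition
therefore forces $\B(y,1/4)$ to have Euclidean diameter $o(|y-x|)$, and
bounded diameter in the Fatou coordinate. If $y_0,\dots,y_m$ all lay in $U$,
then $f^m$ would advance this coordinate by a positive integer, although it
moves $y$ by $o(1)$. So there is a first $j\le m$ with $y_j\notin U$. By
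Transport, Shrinking and $(*)$, a limit of these points $y_j$ is a thin point
of $\omega(z)$. It lies in $f(\overline U)-U$, so it is not parabolic if $U$
is small.

Now let $x\in\omega(z)$ be thin and nonparabolic. For any $\eps$, take a
primitive pair at $x$ with $q$ large. The orbit of $z$ enters $\Omega$, so
$\omega(z)\subseteq X'\subset\A$ by Lemma \ref{trap}. At each
$w\in\omega(z)$, the integer $q'$ is a $2\eps$-return at scale $|V(w)|$, or at
all small scales if $V(w)=0$. By Shrinking $|V(w)|\to0$ as $q\to\infty$. Since
$\eps$ is arbitrary, $w$ is thin by $(*)$.\qed

It remains to count. We first join each free set containing a nonparabolic
thin point to the vicinity of a critical point. Fix $\eps$, and fix $\eta$ as
in Lemma \ref{gen} with $L=1$.

\begin{lemma}\label{reach}
There are $\kappa\le\eta$ and $R$, depending only on $d$, with the following
property. Let $X$ be a free set containing a nonparabolic thin point $x$. Let
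$t$ be so small that $\delta>R+2$ on $X$, and let $R_1\in[R,R+1]$. Then there
are a continuum $S\subseteq K$ meeting $X$ and a point $y\in S\cap J$ such
that
\begin{itemize}
\item $\delta(y)=R_1$, and $\delta\ge R_1$ on $f^i(S)$ for all $i\ge0$;
\item $y$ has $\eta$-returns of size at most $\kappa$ at all scales
$r<\kappa/5\rho(y)$.
\end{itemize}
\end{lemma}

\pf
In this proof, use primitive pairs at $x$ for the parameter $\eps'=\eta/2$ and
a fixed sufficiently small $\eta'$, and let $q\to\infty$ with $t$ fixed. Take
$\kappa$ from Lemma \ref{up} for $\eta$. Take $R-1$ larger than the clearances
required there and in Lemma \ref{push} for $(\eps',\eta')$.

Let $p\in\overline\Omega$ satisfy $a=|V(p)|>0$ and $x\in\Delta(p)$, and put
$B=D(p,300a)$. We claim that the sets $f^j(B)$, $j\le3q'$, shrink and approach
$J$, uniformly in $p$ and $j$. As in (\ref{escape}), none of them is contained
in $K$. On the other hand $h^4(D(p,600a))$ lies in $\{|h'|\le2\}$, which is
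bounded independently of $q'$. Hence $G\to0$ on the nearly round disks
$f^j(D(p,600a))$. If their radii did not tend to $0$, a limit disk would lie
in $K$ and contain some $f^j(B)$. This proves the claim. In particular the
size of the return $q'$ at $(p,a)$ tends to $0$.

Follow the outward flow $p=\phi_{-\sigma is}(x)$, $s\ge0$; if $V(x)=0$, start
instead from a point very close to $x$. While $p\in\overline\Omega$ we have
$x\in\Delta(p)$. The inward flow converges to the center uniformly on the
compact set $\overline\Omega$, so $p$ reaches $\partial\Omega$. By Lemma
\ref{push} the clearance is then less than $R$, whereas initially it exceeds
$R+1$. Stop when it equals $R_1$, and choose $j\le q'$ with
$\delta(p_j)=R_1$. Let $y$ and $S$ be limits of $p_j$ and
$f^j(\overline{\Delta(p)})$ along a subsequence. Then $y\in J$,
$S\subseteq K$, and $S$ meets $X$.

For $i\le q'$, the Jordan domain $f^{i+j}(\Delta(p))$ contains no critical
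point, and its boundary lies in $\bigcup_{l\le3q'}f^l(B)$. Each $f^l(B)$
contains $p_{l\bmod q'}$, so $\delta\ge R_1-o(1)$ on this boundary, and hence
inside. This gives the first assertion.

By Lemma \ref{push} we have $p_j\in\A$, so $q'$ is an $\eta$-return at
$(p_j,|V(p_j)|)$. By the claim, its scale and size tend to $0$, its clearance
is at least $R_1-o(1)$, and $D(p_j,|V(p_j)|/\eta)\not\subset K$. Apply Lemma
\ref{up} and pass to the limit to get the second assertion.\qed

\pf[ of Proposition \ref{count}]
Let $X_1,\dots,X_N$ be disjoint free sets containing nonparabolic thin points,
and let $t$ be small. Lemma \ref{reach} gives points $y(i,R_1)$ and continua
$S(i,R_1)$ for $i\le N$ and $R_1\in[R,R+1]$. All these points lie in the
closed balls of radius $R+1$ about the critical points. So they are covered by
disks $D(w,r(w))$, where $r(w)=\kappa/10\rho(w)$, centered at boundedly many
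of them. Here and below, bounds depend only on $d$.

For each such $w$, let $q$ and $V$ be given by Lemma \ref{gen} at
$(w,r(w))$. By part (a) of that lemma, these functions, rescaled and
normalized, lie in a compact family of nonzero holomorphic functions on
$D(0,2)$. So $V$ has boundedly many zeros in $D(w,3r(w)/2)$. Remove disks of
radius $\beta r(w)$ about them. If $\beta=\beta(d)$ is small, some
$R_1\in[R,R+1]$ is not a value of $\delta$ on any removed disk. Fix this
$R_1$. By compactness there is $\beta'=\beta'(d)>0$ such that
\begin{equation}\label{const}
|V/V(y)-1|\le1/100\ \text{ on }D(y,\beta'r(w)),\qquad
\text{whenever }y=y(i,R_1)\in D(w,r(w)).
\end{equation}
As $0<|V(y)|\le3\eps r(w)$, Lemma \ref{gen}(b) gives a primitive pair $(q,q')$
at $y$, for which the return $q'$ has size at most $\kappa$.

Suppose $N$ exceeds a suitable bound. Then two of the points $y(i,R_1)$ lie
in the same disk $D(w,r(w))$, are within $\beta'r(w)/100$ of each other, and
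have the same sign. By (\ref{const}) the sectors swept out from them overlap,
so they have the same center $\alpha$.

Let $y$ be either point, with continuum $S$ meeting $X_i$. We claim that
$S\subset\Delta(y)$. A geodesic from $y$ to a nearest critical point meets
$\partial\Delta(y)$, say at $u$. We have $|u-y|\ge30|V(u)|$, for otherwise
(\ref{chart}) would put $u$ in $D(y,60|V(y)|)\subset\Delta(y)$. Since the size
is at most $\kappa$, the density $\rho$ is nearly constant on
$D(u,30|V(u)|)$. Hence
\[
\delta(u)\le R_1-25\,|V(u)|\rho(u).
\]
Suppose $S$ meets $\partial\Delta(y)$ at $u'$. By Lemma \ref{loop}(a),
$u=f^j(z)$ and $u'=f^{j'}(z')$, with $j,j'<q'$ and
$z,z'\in D(y^+,2|V(y)|)$. Then $f^{q'-j'+j}(u')=f^j(h(z'))$ lies within
$5|V(u)|$ of $u$, so $\delta<R_1$ at this point. This contradicts Lemma
\ref{reach}, and the claim follows as $S$ is connected.

Thus $\Delta(y)$ contains a point $x'\in X_i$. By Lemma \ref{rigid} it is
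admissible, with center $\alpha$. Either $x'=\alpha$, or $\alpha$ is enclosed
by $\gamma(x')$. Now let $t\to0$. The points $w$ approach the critical set
while $|(f^q)'(w)|\ge1/2$, so $q\to\infty$. By Shrinking and Lemma
\ref{loop}(a), the loop $\gamma(x')$ lies in an arbitrarily small neighborhood
of $X_i$. Along a sequence on which the two indices are constant, a limit of
the points $\alpha$ therefore lies in the polynomial hulls of two different
sets $X_i$.

But these hulls are disjoint. Indeed, a bounded component of
$\mathbb C-X_i$ lies in the interior of $K$, so it is a Fatou component whose
boundary is contained in $X_i$. This contradiction bounds $N$.\qed

\end{document}
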